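# Fontaine's ramification conjecture, with optimal constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fontaine's 1985 conjecture on the ramification of $H^r_{\text{ét}}(X_{\bar K},\mathbb Z/p^n)$ for $X$ proper and smooth over the integers of a $p$-adic field $K$, with no restriction on $p$, $K$, $n$ or $r$. We also determine exactly the largest ramification break of $p^n$-torsion crystalline and semistable representations with Hodge–Tate weights in $[0,r]$.

## 1. Introduction

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$ and absolute ramification index $e$. Let $C$ be the completion of $\bar K$. We use Fontaine's upper numbering $G_K^{(j)}=G_K^{j-1}$. For a finite $G_K$-module $T$, let $\operatorname{br}(T)$ be the infimum of the $j>0$ such that $G_K^{(j)}$ acts trivially on $T$. Define $\operatorname{br}(L/K)$ likewise for a finite Galois extension.

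**Conjecture** (Fontaine [F1]). *If $X$ is proper and smooth over $\mathcal O_K$, then*
$$\operatorname{br}H^r_{\text{ét}}(X_{\bar K},\mathbb Z/p^n)\le e\Big(n+\frac r{p-1}\Big).$$

The case $r=0$ is trivial, so we fix $n,r\ge1$.

### Previous results

Fontaine [F1] proved the bound with $r=1$ for finite flat group schemes. The conjecture was proved for $e=n=1$, $r<p-1$ by Fontaine [F2], and for $e=1$, $r<p-1$ by Abrashkin [A1, A2]. For $n=1$, Čoupek obtained bounds logarithmic in $r$, for odd $p$ in [Č1] and for $e=1$ in [Č2]. These imply the conjectured inequality for large $r$, but not in general.

For torsion semistable representations with weights in $[0,r]$, bounds were proved by Hattori [Ha] for $r<p-1$ and by Caruso–Liu [CL] for odd $p$. The best one was conjectured in [CL] and proved by Caruso [Ca] for odd $p$:
$$1+e(n+\alpha')+\max\Big(e\beta'-p^{-n-\alpha'},\frac e{p-1}\Big),\qquad \frac r{p-1}=p^{\alpha'}\beta',\quad \alpha'\in\mathbb N,\quad\frac1p<\beta'\le1 .$$
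Caruso and Liu asked for a better general bound in the crystalline case. These results do not apply directly to torsion cohomology, which is not known to be a quotient of a lattice with weights in $[0,r]$.

### New results

Put
$$\alpha=\lfloor\log_pr\rfloor,\qquad N=n+\alpha,\qquad \beta=\frac r{p^\alpha(p-1)},\qquad 
\beta^*=\begin{cases}\beta& r=p^\alpha,\\ \beta-\dfrac1{ep^{\alpha+1}}& r\ne p^\alpha.\end{cases}$$
Then $\beta^*\ge\frac1{p-1}$, with equality only if $r=p^\alpha$. Call $T$ *crystalline* (resp. *semistable*) *of type $(n,r)$* if it is killed by $p^n$ and is a quotient of a stable lattice in a crystalline (resp. semistable) representation with weights in $[0,r]$. The cyclotomic character has weight $1$.

**Theorem A.** *Let $p$ and $K$ be arbitrary.*

1. *Let $T$ be crystalline of type $(n,r)$, or let $T=H^r_{\text{ét}}(X_C,\mathbb Z/p^n)$ for a proper smooth $p$-adic formal scheme $X/\mathcal O_K$. Then*
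$$\operatorname{br}(T)\le e(N+\beta).$$
2. *Let $T$ be semistable of type $(n,r)$, or let $T=H^r_{\text{ét}}(X_C,\mathbb Z/p^n)$ for a proper semistable $p$-adic formal scheme $X/\mathcal O_K$. Then*
$$\operatorname{br}(T)\le 1+e(N+\beta^*).$$

**Theorem B.** *For every $K,n,r$, the first bound is attained by a crystalline module of type $(n,r)$, and the second by a semistable module of type $(n,r)$.*

We have $\frac r{p-1}-\beta\ge\frac{p^\alpha-1}{p-1}\ge\alpha$. Hence **Theorem A(1) proves Fontaine's conjecture**, and it is strictly stronger when $r>p$. For representations, A(2) strictly improves Caruso's bound whenever $n\ge2$ and $r$ is not a power of $p$.

### Method

We start from the mechanism of Tian's prismatic–étale comparison theorem [Ti, §§3–4]. There the action of a Galois element $g$ on a crystal is the pullback of its stratification along a map $(1,g)$, and explicit $\delta$-generators of the prismatic envelope control this action modulo $\mu=[\epsilon]-1$.

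We pull the stratification back along pairs of points that are only *close*, working modulo slightly more than $\mu^r$. The two points then define different untilts of $C^\flat$. We choose the second untilt so that a given $g$ acts on it and fixes the splitting field of $T$.

Lemma 3.1 is a variant of [CL, Prop. 2.3.3]. The use of $K(\pi^{1/p^N})$ in §6 follows [Ha, CL], and the threshold in Lemma 3.3(a) also appears in [Ca]. The examples in §7 are polylogarithmic extensions, as in [De].

### Conventions

In §§2–6 we assume $k=\bar k$; this does not change ramification groups. Normalize $v(p)=1$ and put $\mathfrak a_m=\{x:v(x)\ge m\}$. We use the following criterion ([F1, Prop. 1.5], [Yo, Prop. 3.3], [CL, Prop. 4.2.1]).

**(FY)** *Let $L/K$ be finite Galois and $m>0$. Suppose every finite $F/K$ admitting an $\mathcal O_K$-algebra map $\mathcal O_L\to\mathcal O_F/\mathfrak a_m$ contains $L$. Then $\operatorname{br}(L/K)\le em$.*

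Let $\mathcal O^\flat$ be the tilt of $\mathcal O_C$, with maximal ideal $\mathfrak m^\flat$ and valuation $v(x)=v(x^\sharp)$. Put $A=W(\mathcal O^\flat)$ and $B=A/p^n$, and let $\theta:A\to\mathcal O_C$ be Fontaine's map. Choose a generator $\epsilon$ of $\mathbb Z_p(1)\subset\mathcal O^{\flat\times}$ and put
$$\mu=[\epsilon]-1,\qquad \nu=\varphi^{-1}(\mu),\qquad \xi=\mu/\nu .$$
Thus $\ker\theta=\xi A$ and $v(\mu\bmod p)=p/(p-1)$.

## 2. Stratified modules

Let $\pi$ be a uniformizer of $K$ with Eisenstein polynomial $E(u)$, and let $\mathfrak S=W(k)[[u]]$ with $\delta(u)=0$. We treat a crystalline case (cr) and a semistable case (st).

Let $\mathfrak S^{(j)}$ be the $(j+1)$-fold coproduct of the prism $\mathfrak S$ over $\mathcal O_K$, taken in the logarithmic sense in case (st). It is the $(p,E)$-adic completion of
$$\begin{aligned}
&\text{(cr)}&&\mathfrak S\{w_1,\dots,w_j\}/(\delta(u+E(u)w_i))_\delta,&&u_i:=u+E(u)w_i,\\
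&\text{(st)}&&\mathfrak S\{w_1,\dots,w_j\}/(\delta(1+E(u)w_i))_\delta,&&u_i:=u(1+E(u)w_i).
\end{aligned}$$
Braces denote free $\delta$-algebras and $(\ )_\delta$ the generated $\delta$-ideal. With $u_0=u$, the maps $p_i:\mathfrak S\to\mathfrak S^{(j)}$, $u\mapsto u_i$, are flat. See [BS1, Prop. 3.13] and [DL].

A *stratified module* will mean a finitely generated $\mathfrak S/p^n$-module $M$ with the following data:

* a Frobenius $\Phi:\varphi^*M\to M$ and a linear map $\Psi:M\to\varphi^*M$, both composites being $E^r$;
* a Frobenius-equivariant isomorphism $\varepsilon:p_1^*M\to p_0^*M$ over $\mathfrak S^{(1)}$ that is the identity on the diagonal and satisfies the cocycle condition over $\mathfrak S^{(2)}$.

For $0\ne t\in\mathfrak m^\flat$, define $f_t:\mathfrak S\to A$ by $u\mapsto[t]$. Put $\xi_t=E([t])$, $M_t=M\otimes_{f_t}B$, and
$$T_t=\operatorname{Hom}_{B,\varphi}(M_t,B).$$
We also regard elements of $T_t$ as $f_t$-linear maps $M\to B$. Looking at Witt components shows:

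**(2.1)** A finitely generated $\varphi$-stable $B$-submodule of $W_n(C^\flat)$ lies in $B$.

The étale $\varphi$-module $M_t\otimes_BW_n(C^\flat)$ equals $V_t\otimes_{\mathbb Z/p^n}W_n(C^\flat)$, where $V_t$ is its finite group of $\varphi$-invariants. By (2.1), $T_t$ is the dual of $V_t$.

Write $t\sim t'$ if $[t']\equiv[t]\bmod\xi_t$. In that case $(f_t,f_{t'})$ extends to a $\delta$-map $\mathfrak S^{(1)}\to A$. It sends $w_1$ to $([t']-[t])/\xi_t$ in case (cr), and to $([t'/t]-1)/\xi_t$ in case (st). Pulling back $\varepsilon$ gives $\varepsilon_{t,t'}:M_{t'}\to M_t$. For $g\in G_K$ with $gt\sim t$, define
$$\rho_t(g)h=(g\circ h)\circ\varepsilon_{gt,t}\qquad(h\in T_t),$$
noting that $g\circ h\in T_{gt}$.

If $t^\sharp=\pi$, this is defined for every $g$. By the cocycle condition it is a representation $T(M)$ of $G_K$, independent of the choice of such $t$ up to isomorphism.

**Proposition 2.1.** *Each of the following is $T(M)$ for a stratified module of type* (cr), *respectively* (st):

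(a) *$\Lambda/p^n$, for a lattice $\Lambda$ in a crystalline, respectively semistable, representation with weights in $[0,r]$;*

(b) *the dual of $H^r_{\text{ét}}(X_C,\mathbb Z/p^n)$, for $X$ proper and smooth, respectively proper and semistable.*

*Proof.* (a) The dual of $\Lambda$ is the étale realization of a prismatic, respectively log prismatic, $F$-crystal in vector bundles on $\mathcal O_K$ ([BS2, Thm. 5.6], [DL]). Its value on $\mathfrak S$ is the Breuil–Kisin module, which has height at most $r$ [Ki]. Reduce this module and its descent datum modulo $p^n$.

(b) Let $\Delta$ be the (log) prismatic complex on $X_{\text{ét}}$ relative to $\mathfrak S$. We use three facts from [BS1, Thms. 1.8, 15.3] and [KY, Thm. 2].

* The cohomology sheaves of $\Delta/E$ are the vector bundles of (log) differential forms. In particular $R\Gamma(X,\Delta)$ is perfect.
* Its formation commutes with base change of bounded (prelog) prisms.
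* Frobenius induces $\varphi^*\Delta\simeq L\eta_E\Delta$.

Put $M=H^r(X,\Delta/p^n)$, with derived reduction. Base change and flatness of the $p_i$ give $\varepsilon$.

The cohomology sheaves of $\Delta/E$ have no $p$-torsion. Hence $(L\eta_E\Delta)/p^n\simeq L\eta_E(\Delta/p^n)$ by [Bh, Lemma 5.16]. For the same reason $\Delta/(p^n,E)$ lies in degrees $\ge0$. So $\Delta/p^n$ lies in degrees $\ge0$ and its $\mathcal H^0$ has no $E$-torsion. By [BMS, Lemma 6.9], the map
$$\tau^{\le r}L\eta_E(\Delta/p^n)\to\tau^{\le r}(\Delta/p^n)$$
has a two-sided inverse up to $E^r$. Taking $H^r(X,-)$ gives $\Psi$. (For smooth $X$, compare [LL].)

For $t^\sharp=\pi$, the map $f_t$ is flat [BMS, Lemma 4.30]. The étale comparison theorem therefore gives $V_t\cong H^r_{\text{ét}}(X_C,\mathbb Z/p^n)$, equivariantly for $G_K$. For smooth $X$ this is [BS1, Thm. 1.8(4)]. For semistable $X$, reduce modulo $p^n$ the Frobenius- and Galois-equivariant isomorphism of [Ti, Thm. 0.4(2)] (see also [KY]):
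$$R\Gamma(X,\Delta)\otimes^L_{\mathfrak S,\varphi f_t}A[1/\mu]\simeq R\Gamma_{\text{ét}}(X_C,\mathbb Z_p)\otimes^L A[1/\mu].$$

In both (a) and (b), $G_K$ acts by functoriality in the (log) prism $A$. Both $f_t$ and $gf_t=f_{gt}$ factor through $\mathfrak S^{(1)}\to A$, so $g$ acts on $M_t$ by $\varepsilon_{t,gt}\circ(1\otimes g)$. The dual action is $\rho_t$. ∎

It suffices to prove Theorem A for $T=T(M)$, with $M$ as in this proposition.

## 3. Three lemmas on Witt vectors

Put
$$\mathfrak w=W_n(\mathfrak m^\flat)=\bigcup_{c\in\mathfrak m^\flat}[c]B,\qquad I=\nu^r\mathfrak w,\qquad J=\mu^r\mathfrak w=\xi^rI .$$
These ideals are open and stable under $\varphi$ and $G_K$. Note that $\nu\in\mathfrak w$.

**Lemma 3.1.** *Suppose $\xi_tB=\xi B$. Every $B$-linear $\varphi$-equivariant map $\bar h:M_t\to B/J$ is congruent modulo $I$ to a unique element of $T_t$.*

*Proof.* First, a finitely generated ideal $\mathfrak r\subset I$ with $\xi^r\mathfrak r\subset\varphi(\mathfrak r)$ is zero. Indeed, write $\mathfrak r=\nu^r\mathfrak s$ with $\mathfrak s\subset[c]B$ and $c\in\mathfrak m^\flat$. Then $\mathfrak s\subset\varphi(\mathfrak s)$, so $\mathfrak s\subset\bigcap_j[c^{p^j}]B=0$. Applied to the image of the difference of two solutions, this gives uniqueness.

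For existence, rescale $\Psi$ on $M_t$ so that both composites are $\xi^r$. Choose a surjection $B^d\to M_t$; its kernel $\mathcal R$ is finitely generated. Lift $\bar h$ to a row vector $x$ and $\Psi$ to a matrix $Y$, so that $Y\mathcal R\subset\varphi(\mathcal R)$. Equivariance of $\bar h$ gives
$$\varphi(x)Y=\xi^rx+\mu^ry_0,\qquad y_0\in\mathfrak w^d .$$
The equation $y=y_0+\varphi(y)Y$ has a solution in $\mathfrak w^d$, found by iteration. Then $x'=x+\nu^ry$ satisfies $\varphi(x')Y=\xi^rx'$.

The ideal $\mathfrak r=x'\mathcal R$ lies in $I$ and satisfies $\xi^r\mathfrak r\subset\varphi(\mathfrak r)$, so it vanishes. Thus $x'$ defines $h:M_t\to B$ with $\varphi^*h\circ\Psi=\xi^rh$. Composing with $\Phi$ and cancelling $\xi^r$ shows that $h\in T_t$. ∎

**Lemma 3.2.** *If $y\in A$ and $\delta(y)\in yA$, then*
$$D(y):=(p^{N-j}y^{p^j}:0\le j\le N)$$
*is a $\delta$-ideal. This applies to $y=\nu$ and to Teichmüller elements.*

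*Proof.* From $\varphi(y)\equiv y^p\bmod py$ we get $\varphi(y)^{p^j}\equiv y^{p^{j+1}}\bmod p^{j+1}y$. So $\delta(y^{p^j})\in p^jyA$. Now
$$\delta(p^{N-j}y^{p^j})=p^{N-j}\delta(y^{p^j})+y^{p^{j+1}}\delta(p^{N-j}).$$
The first term lies in $p^NyA$. The second is zero if $j=N$, and lies in $p^{N-j-1}y^{p^{j+1}}A$ otherwise. ∎

**Lemma 3.3.** *Let $\lambda\in\mathcal O^\flat$.*

(a) *If $v(\lambda)>p^N\beta$, then $W_n(\lambda\mathcal O^\flat)\subset J$.*

(b) *If $r\ge2$, $v(t)=1/e$ and $v(\lambda)>p^N\beta-p^{n-1}/e$, then $[t]W_n(\lambda\mathcal O^\flat)\subset J$.*

*Proof.* Put $c=\lambda^{1/p^{n-1}}$. The ideal $W_n(\lambda\mathcal O^\flat)$ is generated by the elements $p^{n-1-j}[c]^{p^j}$ for $0\le j<n$. Note that $p^N\beta=p^{n-1}\cdot\frac{rp}{p-1}$.

(a) We have $[c]\equiv\mu^r[c']\bmod p$ with $c'\in\mathfrak m^\flat$. Hence $[c]^{p^j}\equiv(\mu^r[c'])^{p^j}\bmod p^{j+1}$, and each generator lies in $J$.

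(b) For $j=0$, use $v(tc)>rp/(p-1)$. For $j\ge1$, write $[c]\equiv\mu^{r-1}[c']\bmod p$ with $c'\in\mathfrak m^\flat$ and argue as in (a), using $(r-1)p^j\ge r$. ∎

## 4. Changing the untilt

**Lemma 4.1.** *Let $F/K$ be finite, $g\in G_F$ and $0\ne x\in\mathfrak m_F$. There is a $g$-invariant $\tilde x\in W(\mathfrak m^\flat)$, not divisible by $p$, with $\theta(\tilde x)=x$.*

*Proof.* For $y\in1+\mathfrak m_F$, choose $y^\flat$ with $y^{\flat\sharp}=y$. The rule $y\mapsto g(y^\flat)/y^\flat$ defines a homomorphism
$$1+\mathfrak m_F\to\mathbb Z_p(1)/(g-1)\mathbb Z_p(1).$$
It is $\mathbb Z_p$-linear because the target is $p$-adically separated, so its image is a cyclic $\mathbb Z_p$-module. The quotient $(1+\mathfrak m_F)/(1+\mathfrak m_F^2)\cong k$ is not cyclic. Hence the kernel contains some $y$ with $y-1$ a uniformizer.

For this $y$ we can choose $y^\flat$ fixed by $g$. Write $x=(y-1)^jH(y-1)$ with $j\ge1$, $H\in W(k)[X]$ and $H(0)$ a unit. Take $\tilde x=([y^\flat]-1)^jH([y^\flat]-1)$. ∎

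The next proposition says that an approximate embedding of $L$ into $F$ conjugates any given element of $G_F$ into $G_L$, by an endomorphism of the tilt.

**Proposition 4.2.** *Let $L,F$ be finite over $K$, let $m>0$, and let $\eta:\mathcal O_L\to\mathcal O_F/\mathfrak a_m$ be an $\mathcal O_K$-algebra map. For each $g\in G_F$ there are $g'\in G_L$ and a continuous $k$-algebra embedding $\iota:\mathcal O^\flat\to\mathcal O^\flat$ such that*

1. *$g\iota=\iota g'$;*
2. *$(\iota c)^\sharp\equiv\eta(c^\sharp)\bmod\mathfrak a_m$ whenever $c^\sharp\in\mathcal O_L$.*

*Proof.* Let $\varpi$ be a uniformizer of $L$, with Eisenstein polynomial $E_L$ over $W(k)$. Lift $\eta(\varpi)$ to a nonzero $x\in\mathfrak m_F$. Take $\tilde x$ as in Lemma 4.1 and put $\xi'=E_L(\tilde x)$.

This element is nonzero modulo $p$, and its image in $W(k)$ is $p$ times a unit. So it is primitive of degree one. Consequently $A/\xi'$ is the ring of integers of a complete algebraically closed field $C'$ of characteristic $0$, whose tilt is canonically $C^\flat$ [FF, Ch. 2].

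The rule $\varpi\mapsto\tilde x$ embeds $L$ in $C'$. Extend it to a continuous embedding $j:C\to C'$. Since $g$ fixes $\tilde x$, it acts on $C'$ and fixes $j(L)$. It therefore preserves the algebraic closure of $j(L)$, so $gj=jg'$ for some $g'\in G_L$. Let $\iota$ be the tilt of $j$. This gives (1).

Since $\theta(\xi')=E_L(x)\in\mathfrak a_m$, the map $\theta$ induces $A/\xi'\to\mathcal O_C/\mathfrak a_m$. Its composite with $j|_{\mathcal O_L}$ is $\eta$. Applying it to the identity $[\iota c]=j(c^\sharp)$ in $A/\xi'$ gives (2). ∎

We also write $\iota$ for the induced maps on Witt vectors. Let $t^\sharp=\pi$ and $t'=\iota t$. Since $T_t$ is the dual of $V_t$, the map $h\mapsto\iota\circ h$ is a bijection $T_t\to T_{t'}$. Applying $\iota$ to $g't\sim t$ gives $gt'\sim t'$, and $\varepsilon_{gt',t'}$ is the base change of $\varepsilon_{g't,t}$ along $\iota$. Therefore
$$\rho_{t'}(g)(\iota\circ h)=\iota\circ(\rho_t(g')h).\tag{4.1}$$

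## 5. Proof of Theorem A(1)

Fix a rational number $m>N+\beta$. Choose $b\in\mathcal O^\flat$ with $v(b)=m-N$, and put
$$d=p^N[b],\qquad \mathcal C=\{t\in\mathcal O^\flat: t^\sharp\equiv\pi\bmod\mathfrak a_m\}.$$
The set $\mathcal C$ and the ideal $dA$ are $G_K$-stable, and $\theta(d)$ generates $\mathfrak a_m$.

**Step 1: dividing by $\xi_t$.** The element $\xi$ is a nonzerodivisor on $A/d$, because $A$ and $A/\xi$ are domains and $\theta(d)\ne0$.

For $t\in\mathcal C$ we have $\theta(\xi_t)\in\mathfrak a_m$, so $\xi_t=c\xi+c'd$. Since $v(t)=1/e$, reduction modulo $p$ shows that $c$ is a unit. Thus $\xi_tB=\xi B$, and $\xi_t$ is a unit multiple of $\xi$ in $A/d$.

For $t,t'\in\mathcal C$ we have $[t']-[t]\in(\xi,d)$. Hence there is a unique $w(t,t')\in A/d$ with
$$\xi_t\,w(t,t')=[t']-[t].$$

**Step 2: pulling back the stratification.** Let $\bar A$ be the $(p,\xi)$-adic completion of $A/D([b])$. It is an $A/d$-algebra, and it is a $\delta$-ring by Lemma 3.2. We have $D([b])B=W_n(b^{p^N}\mathcal O^\flat)$ and $v(b)>\beta$. So Lemma 3.3(a) gives a map $\bar A\to B/J$ commuting with $\varphi$ and $G_K$.

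For $t_0,\dots,t_j\in\mathcal C$, the presentation in §2 gives a $\delta$-map
$$\mathfrak S^{(j)}\to\bar A,\qquad u\mapsto[t_0],\quad w_i\mapsto w(t_0,t_i).$$
Indeed, $u_i$ goes to $[t_i]$, which is killed by $\delta$.

These maps are compatible with the three face maps $\mathfrak S^{(1)}\to\mathfrak S^{(2)}$. Only the face $(1,2)$ needs checking. Put $Q(X,Y)=(E(Y)-E(X))/(Y-X)$. This face sends $w_1$ to the element $w_{12}$ determined by
$$(1+Q(u,u_1)w_1)\,w_{12}=w_2-w_1,$$
where the first factor is the unit $E(u_1)/E(u)$. The elements $w(t_0,t_1),w(t_0,t_2),w(t_1,t_2)$ satisfy the same identity in $A/d$, as one sees by multiplying by $\xi_{t_0}$. This proves the compatibility.

Pulling back $\varepsilon$ now gives $\varphi$-equivariant isomorphisms
$$\bar\varepsilon_{t,t'}:M_{t'}/JM_{t'}\to M_t/JM_t\qquad(t,t'\in\mathcal C)$$
satisfying the cocycle condition. They are $G_K$-equivariant because $g\,w(t,t')=w(gt,gt')$. If $t\sim t'$, then $\bar\varepsilon_{t,t'}$ is the reduction of $\varepsilon_{t,t'}$.

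**Step 3: transport.** By Lemma 3.1 there is a unique map $\tau_{t,t'}:T_t\to T_{t'}$ with
$$\tau_{t,t'}(h)\equiv h\circ\bar\varepsilon_{t,t'}\pmod I .$$
Write $g_*h=g\circ h$. Uniqueness gives
$$\tau_{t,t}=1,\qquad \tau_{t',t''}\tau_{t,t'}=\tau_{t,t''},\qquad g_*\tau_{t,t'}=\tau_{gt,gt'}g_* .$$
In particular every $\tau_{t,t'}$ is bijective. If $gt\sim t$, then $\rho_t(g)=\tau_{gt,t}g_*$. Hence, if also $gt'\sim t'$,
$$\tau_{t,t'}\rho_t(g)=\tau_{gt,t'}g_*=\rho_{t'}(g)\tau_{t,t'}.\tag{5.1}$$

**Step 4: conclusion.** Let $L$ be the splitting field of $T$. Let $\eta:\mathcal O_L\to\mathcal O_F/\mathfrak a_m$ be an $\mathcal O_K$-algebra map, and let $g\in G_F$. Take $\iota$ and $g'$ from Proposition 4.2. Choose $t$ with $t^\sharp=\pi$, and put $t'=\iota t$.

Since $\eta(\pi)=\pi$, we have $t'\in\mathcal C$. Since $g'\in G_L$, (4.1) gives $\rho_{t'}(g)=1$. By (5.1), $\rho_t(g)=1$. Thus $L\subset F$, and (FY) gives $\operatorname{br}(T)\le em$. Let $m$ decrease to $N+\beta$. ∎

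## 6. Proof of Theorem A(2)

Now $M$ is of type (st). Fix a root $\pi_N$ of $X^{p^N}-\pi$.

**Lemma 6.1.** *If $(t^{1/p^N})^\sharp=\pi_N$ and $g$ fixes $\pi_N$, then $\rho_t(g)h\equiv g\circ h\bmod\nu^{r+1}$ for all $h\in T_t$, as maps $M\to B$.*

*Proof.* We have $gt=\epsilon_0^{p^N}t$ with $\epsilon_0\in\mathbb Z_p(1)$, so $[\epsilon_0]-1\in\mu A=\xi_t\nu A$. The map defining $\varepsilon_{t,gt}$ sends $w_1$ to
$$\sum_{i\ge1}\binom{p^N}i\frac{([\epsilon_0]-1)^i}{\xi_t}.$$
The $i$-th term lies in $p^{N-v(i)}\nu^iA\subset D(\nu)$. By Lemma 3.2, all $\delta^j(w_1)$ also map into $D(\nu)$. Moreover
$$D(\nu)B\subset\nu^{p^{\alpha+1}}B\subset\nu^{r+1}B.$$
So the map $\mathfrak S^{(1)}\to B/\nu^{r+1}$ factors through the diagonal, where $\varepsilon$ is the identity. ∎

**Proposition 6.2.** *Let $L,F$ be finite extensions of $K(\pi_N)$, with $G_L$ acting trivially on $T$. Let $\eta:\mathcal O_L\to\mathcal O_F/\mathfrak a_m$ be an $\mathcal O_{K(\pi_N)}$-algebra map. If $m>\beta^*+v(\pi_N)$, then $G_F$ acts trivially on $T$.*

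*Proof.* Let $g\in G_F$, and take $\iota$ and $g'$ from Proposition 4.2. Choose $t_0$ with $(t_0^{1/p^N})^\sharp=\pi_N$, and put $t'=\iota t_0$. Then $(t'^{1/p^N})^\sharp\equiv\pi_N\bmod\mathfrak a_m$.

If $v(x-y^p)\ge s$, then some $p$-th root $x_1$ of $x$ satisfies $v(x_1-y)\ge s/p$. Choosing roots successively, we find $t$ with $(t^{1/p^N})^\sharp=\pi_N$ and
$$v\big((t^{1/p^{N+j}})^\sharp-(t'^{1/p^{N+j}})^\sharp\big)\ge m/p^j\qquad(j\ge0).$$
Taking $j$ large shows that $v(t-t')\ge p^Nm$.

We claim that $[t']-[t]\in J$. If $r=p^\alpha$, then $m>\beta$, and we apply Lemma 3.3(a) to $\lambda=t'-t$. Otherwise $r\ge2$, and $\lambda=t'/t-1$ satisfies
$$v(\lambda)>p^N\beta^*=p^N\beta-p^{n-1}/e.$$
We then apply Lemma 3.3(b) to $[t']-[t]=[t]([t'/t]-1)$.

Thus $f_t\equiv f_{t'}\bmod J$. Since $J\subset\xi\mathfrak w$, it follows that $\iota(\xi)B=\xi_{t'}B=\xi B$. The element $x=\iota(\nu)/\nu\in W_n(C^\flat)$ therefore satisfies $\varphi(x)\in xB$. By (2.1), $x\in B$. Hence both $\nu^{r+1}$ and $\iota(\nu)^{r+1}$ lie in $I$.

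Let $h\in T_t$. By Lemma 3.1 there is $h'\in T_{t'}$ with $h'\equiv h\bmod I$. Write $h'=\iota\circ h_0$ with $h_0\in T_{t_0}$. Applying Lemma 6.1 to $(t,g)$ and to $(t_0,g')$, we get, modulo $I$,
$$\rho_t(g)h\equiv gh\equiv gh'=\iota(g'h_0)\equiv\iota(\rho_{t_0}(g')h_0)=h'\equiv h .$$
Uniqueness in Lemma 3.1 gives $\rho_t(g)h=h$. ∎

To finish, let $L$ be the compositum of the splitting fields of $T$ and of $X^{p^N}-\pi$. Let $m>1/e+N+\beta^*$, and let $\eta:\mathcal O_L\to\mathcal O_F/\mathfrak a_m$ be an $\mathcal O_K$-algebra map. Since $m>v(\pi)$, the map $\eta$ preserves valuations smaller than $m$. Put
$$m'=m-1/e-N+v(\pi_N)>\beta^*+v(\pi_N)\ge\tfrac1{p-1}+v(\pi_N).$$

Let $\omega$ be a root of $X^{p^N}-\pi$, and let $y\in\mathcal O_F$ lift $\eta(\omega)$. Then $y^{p^N}/\pi\in1+\mathfrak a_{m-1/e}$. Using the logarithm and exponential, this is the $p^N$-th power of an element of $1+\mathfrak a_{m-1/e-N}$ in $F$. So $F$ contains a root $\omega^*$ of $X^{p^N}-\pi$ with $\eta(\omega)\equiv\omega^*\bmod\mathfrak a_{m'}$.

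Differences of distinct roots have valuation at most $v(\pi_N)+\frac1{p-1}<m'$. Hence $\omega\mapsto\omega^*$ is a permutation, and $F$ contains all the roots. After composing $\eta$ with an element of $\operatorname{Gal}(L/K)$, we may assume $\pi_N^*=\pi_N$. Proposition 6.2, applied with $m'$, now gives $L\subset F$. By (FY), $\operatorname{br}(L/K)\le1+e(N+\beta^*)$. ∎

## 7. Proof of Theorem B

It suffices to construct examples over a finite unramified extension of $K$. Induction back to $K$ preserves the type and does not decrease the break.

### The examples

In case (st), put $z=\pi$ and $\beta_0=\beta^*$. In case (cr), put $z=[c](1+\pi)$ and $\beta_0=\beta$; the uniformizer $\pi$ and $c\in\bar{\mathbb F}_p\setminus\{0,1\}$ will be chosen at the end. The break to be attained is $em_0$, where
$$m_0=v(z)+N+\beta_0 .$$

Let $\mathcal Z$ be the $\mathbb Z_p(1)$-torsor of compatible systems of $p$-power roots of $z$. Identify it with $\mathbb Z_p$ by $a\mapsto(\zeta_{p^j}^az_j)_j$; then $G_K$ acts by affine maps. Let $\Lambda_l$ be the dual of the module of $\mathbb Z_p$-valued polynomial functions on $\mathcal Z$ of degree $<l$. Thus $\Lambda_l[1/p]$ is the $(l-1)$-st symmetric power of the Kummer extension attached to $z$.

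The units $1-X$ of the algebras $K[X]/(X^{p^j}-z)$ are compatible under norms. Kummer theory and Shapiro's lemma give a class in $H^1(G_K,\mathbb Z_p[[\mathcal Z]](1))$, and hence an extension
$$0\to\Lambda_r(1)\to\Pi\to\mathbb Z_p\to0 .$$
From subobject to quotient, $\Pi[1/p]$ has graded pieces $\mathbb Q_p(r),\dots,\mathbb Q_p(0)$. It is thus ordinary, hence semistable [PR].

The monodromy operator lowers slopes by one, so it vanishes if it vanishes on each subquotient formed by two consecutive pieces. These subquotients are twists of the Kummer extensions of $z$ and $1-z$. In case (cr) both elements are units, so $\Pi[1/p]$ is crystalline.

Therefore $T=(\Pi\oplus\Lambda_{r+1})/p^n$ has the required type. To compute its break we may again assume $k=\bar k$. Let $L$ be its splitting field.

We have $(1+X)^a\equiv1\bmod(p^n,X^{r+1})$ exactly when $p^N\mid a$. So the image of $\mathcal Z$ in $\Lambda_{r+1}/p^n$ is $\mathcal Z/p^N$, and $L$ contains $y=z_N$ and $\zeta=\zeta_{p^N}$. Pair the extension class with the function $Q_0(a)=\binom a{r-1}$. This shows that $f(y,\zeta)=w^{p^n}$ for some $w\in\mathcal O_L^\times$, where
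$$f(Y,Z)=\prod_{a=0}^{p^N-1}(1-Z^aY)^{Q_0(a)}.$$

### Passing to a disc

Let $R=\mathcal O_C\langle S\rangle$, with the Gauss valuation $v$. Call an element *linear of size $s$* if it lies in $\lambda S(1+\mathfrak m_CR)$ with $v(\lambda)=s$. For $s>\frac1{p-1}$, this property is preserved by $G\mapsto\log(1+G)$ and $G\mapsto\exp(G)-1$.

**Lemma 7.1.** *If $G\in R[1/p]$, $G(0)=1$ and $j\ge1$, then $G^{p^j}-1$ is not linear of size $j+\frac1{p-1}$.*

*Proof.* Suppose it is. Then $G^p=\exp(p^{1-j}\log G^{p^j})$, so we may assume $j=1$. Write $G=1+\lambda H$ with $\lambda^{p-1}=-p$. The expression $(G^p-1)/\lambda^p$ is a monic integral polynomial in $H$, congruent to $H^p-H$. So $H\in R$, and $\bar H^p-\bar H$ has degree one in $k[S]$. This is impossible. ∎

Suppose that $\operatorname{br}(L/K)<em_0$. Let $P\in\mathcal O_K[X]$ be the minimal polynomial of a uniformizer $\varpi$ of $L$. By [F1, Prop. 1.3],
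$$\operatorname{br}(L/K)/e=v(P'(\varpi))+\max_{\sigma\ne1}v(\sigma\varpi-\varpi).$$
Substitute $X=\varpi+\lambda S$, with $v(\lambda)=m_0-v(P'(\varpi))$. Then $P=\prod_\sigma(\lambda S+\varpi-\sigma\varpi)$ is linear of size $m_0$.

Choose $Y,Z,\mathsf W\in\mathcal O_K[X]$ with values $y,\zeta,w$ at $\varpi$, and write $Y^{p^N}-z=PU$. Evaluating at $X=0$, the left side is congruent modulo $\pi^2$ to $-\pi$ in case (st), and to $-[c]\pi$ in case (cr). So $U$ has unit constant term. It follows that $(Y/y)^{p^N}-1$ is linear of size $N+\beta_0$.

If $r=p^\alpha$, this contradicts Lemma 7.1. Assume from now on that $r>p^\alpha$, so that $\beta_0>\frac1{p-1}$. Then
$$Y=y\exp(\ell),\qquad \ell\text{ linear of size }\beta_0 .$$

Write $\Phi_{p^N}(Z)=PU'$, where $\Phi_{p^N}$ is the cyclotomic polynomial. From $Z^{p^N}-1=(Z^{p^{N-1}}-1)PU'$ we first get $Z=\zeta\exp(\ell')$ with $v(\ell')>\frac1{p-1}$. Hence $Z^{p^{N-1}}-1\in(\zeta_p-1)(1+\mathfrak m_CR)$. Comparing with $\exp(p^N\ell)-1=PU/z$ gives
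$$\ell'=(\zeta_p-1)\kappa\ell,\qquad \kappa\in R,\quad\kappa\equiv z\,(U'/U)|_{X=0}\bmod\mathfrak m_CR .$$
Since $p^N>2$, we have $\Phi_{p^N}(Z)|_{X=0}\equiv p\bmod\pi^2$. Thus $\bar\kappa=0$ in case (st), and $\bar\kappa=-\overline{p/\pi}$ in case (cr).

### An exponential sum

Put $\gamma=\frac1{p^\alpha(p-1)}$, so that $\beta=r\gamma$. Sums over $a$ run from $0$ to $p^N-1$.

**Lemma 7.2.** *Let $\omega^{p^N}=1$, and let $Q$ be an integer-valued polynomial of degree $<l$. Then*
$$v\Big(\sum_aQ(a)\omega^a\Big)\ge n+\tfrac1{p-1}-(l-1)\gamma-\min(\gamma,v(\omega-1)).$$
*Equality holds if $Q=Q_0$, $l=r$ and $\omega$ has order $p^{\alpha+1}$.*

*Proof.* Choose $\varrho\in C$ with $v(\varrho)=\gamma$. Then
$$\sum_j\Big(\sum_a\binom aj\omega^a\Big)\varrho^jX^j=\frac{(1+\varrho X)^{p^N}-1}{\omega\varrho X+\omega-1}.$$
The coefficient of $X^i$ in the numerator has valuation $N-v(i)+i\gamma$. The minimum is $n+\frac1{p-1}$, attained exactly at $i=p^\alpha$ and $i=p^{\alpha+1}$. Multiplicativity of the Gauss norm gives the inequality for the $\binom aj$, and hence for $Q$.

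If $\omega$ has order $p^{\alpha+1}$, the normalized reduction of the denominator is $X-x_0$ with $x_0\ne0$. That of the quotient is then a nonzero multiple of
$$X^{p^\alpha}\,\frac{X^{D}-x_0^{D}}{X-x_0},\qquad D=p^{\alpha+1}-p^\alpha.$$
All its coefficients in degrees $p^\alpha,\dots,p^{\alpha+1}-1$ are nonzero, including that of $X^{r-1}$. ∎

Put $V=n+\frac1{p-1}-\beta_0$ and $\Sigma_{i,j}=y^i\sum_aa^jQ_0(a)\zeta^{ai}$. We claim that
$$v(\Sigma_{i,j})\ge V-j\gamma\quad(i\ge1,\ j\ge0),\qquad v(\Sigma_{p^{n-1},0})=V,\tag{7.1}$$
and that in case (st) the inequality is strict for $i\ne p^{n-1}$.

In case (cr) this is Lemma 7.2. In case (st), we have $v(y^{p^{n-1}})=1/(ep^{\alpha+1})=\beta-\beta_0$, which settles $i\ge p^{n-1}$. For $i<p^{n-1}$, write $v(i)=n-1-s$ with $s\ge1$. Then $v(\zeta^i-1)=\gamma p^{-s}$, so the bound of Lemma 7.2 increases by $\gamma(1-p^{-s})$ compared with $i=p^{n-1}$. The valuation of $y^i$ decreases by at most $(1-p^{-s})/(ep^{\alpha+1})$, which is smaller. This proves the claim.

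### The contradiction

Let $g_s(x)=(x\frac d{dx})^s\log(1-x)$. For $s\ge1$ this lies in $x\mathbb Z[x]/(1-x^{p^N})^s$, and
$$g_1(x)=-\frac{x+\dots+x^{p^N}}{1-x^{p^N}}.$$
Taylor expansion gives
$$\log\frac{f(Y,Z)}{f(y,\zeta)}=\sum_{s\ge1}\frac{\ell^s}{s!}\sum_aQ_0(a)\big(1+a(\zeta_p-1)\kappa\big)^sg_s(\zeta^ay).\tag{7.2}$$
At $x=\zeta^ay$ the denominators are powers of the unit $1-z$. Since $v(\zeta_p-1)\ge\gamma$, (7.1) shows that every inner sum has valuation at least $V$. Since $\beta_0>\frac1{p-1}$, the terms with $s\ge2$ have valuation greater than $V+\beta_0$. They are also divisible by $S$.

The term with $s=1$ is
$$-\frac\ell{1-z}\sum_{i=1}^{p^N}\big(\Sigma_{i,0}+(\zeta_p-1)\kappa\,\Sigma_{i,1}\big).$$
Divide the sum by a fixed element of valuation $V$ and reduce modulo $\mathfrak m_CR$.

* In case (st), only $\Sigma_{p^{n-1},0}$ contributes, and we get a nonzero constant.
* In case (cr), we get the constant $(H_0+\bar\kappa H_1)(c^{1/p^N})$. Here $H_0,H_1\in k[X]$ do not depend on $c$ or $\pi$, and $H_0\ne0$ by (7.1). First choose $\pi$ so that $H_0+\bar\kappa H_1\ne0$. This is automatic if $e>1$. If $e=1$, it excludes at most one value of $\overline{p/\pi}\in\bar{\mathbb F}_p^\times$. Then choose $c$ so that the constant is nonzero.

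In both cases (7.2) is linear of size $V+\beta_0=n+\frac1{p-1}$. Finally, $\mathsf W^{p^n}-f(Y,Z)$ is divisible by $P$, which is linear of size $m_0>n+\frac1{p-1}$. Hence $(\mathsf W/w)^{p^n}-1$ is linear of size $n+\frac1{p-1}$. This contradicts Lemma 7.1.

So $\operatorname{br}(T)\ge em_0$, and equality follows from Theorem A. ∎
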